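\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rm}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\osc}{osc}

\title{Soliton Resolution and Growth of the Critical Norm for an Energy Subcritical Wave Equation on $\Rm^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study radial solutions of $\partial_t^2u-\Delta u=\phi(x)|u|^{p-1}u$ on $\Rm^3$, where $3<p<5$ and $\phi$ is radial and continuous with a limit at infinity. If the critical Sobolev norm is bounded along one sequence of times tending to the end of the lifespan, then the solution is global and, along a subsequence, splits into a free wave and a stationary solution. For analytic $\phi$ the splitting holds for all large times. We also prove logarithmic lower bounds for the critical Sobolev and Lebesgue norms at a finite blow-up time, for data of finite energy. When $\phi\equiv1$, the critical Sobolev norm of a global non-scattering solution grows at least like $(\log t)^{1/2}$. This rate is attained by a solution whose critical Lebesgue norm stays bounded.
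\end{abstract}

\section{Introduction}

\paragraph{Pure power nonlinearity} Let $s_p=\frac32-\frac2{p-1}$ and $H=\dot H^{s_p}\times\dot H^{s_p-1}(\Rm^3)$. For the equation $\partial_t^2u-\Delta u=\pm|u|^{p-1}u$ with $3<p<5$, Shen \cite{S13} proved that radial solutions bounded in $H$ scatter. In the defocusing case Dodson \cite{Do} removed the bound, and Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} removed the symmetry. In the focusing case these results leave only the information that the norm of a non-scattering radial solution is unbounded. Killip, Stovall and Visan \cite{KSV} proved unboundedness without symmetry for finite time blow-up in $H^1\times L^2$.

Duyckaerts and Roy \cite{DR} showed that for $p>5$ the norm of a non-scattering radial solution tends to infinity. Duyckaerts and Yang \cite{DY} proved this for $3<p<5$ in a space strictly smaller than $H$, and conjectured it for $H$. They also asked for explicit lower bounds and for weaker norms, as in the work of Merle and Rapha\"el \cite{MR} on the Schr\"odinger equation, and whether the norm of a global solution can tend to infinity.

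\paragraph{Topic of this work} Throughout, $3<p<5$ and $u$ is a radial solution, with forward lifespan $[0,T_+)$, of
\[
 \partial_t^2u-\Delta u=\phi(x)|u|^{p-1}u,\qquad \vec u(0)=(u,\partial_tu)|_{t=0}\in H. \tag{CP1}
\]
The coefficient $\phi:\Rm^3\to[-1,1]$ is radial and continuous, and has a limit $\phi(\infty)$ at infinity. Let $\Sigma\subset\dot H^{s_p}$ be the set of radial $C^2$ solutions of $-\Delta W=\phi|W|^{p-1}W$ in that space, including zero. Our starting point is the following result.

\begin{theorem}[Shen \cite{S15}]\label{shen}
If $\Sigma=\{0\}$ and $\sup_{[0,T_+)}\|\vec u(t)\|_H<\infty$, then $T_+=\infty$ and $u$ scatters.
\end{theorem}

We weaken the second hypothesis and remove the first.

\begin{theorem}\label{main}
Assume $\liminf_{t\to T_+}\|\vec u(t)\|_H<\infty$. Then $T_+=\infty$, and there is a radial free wave $v_L$ with data in $H$ for which the following hold.
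\begin{itemize}
\item[(a)] Every sequence $t_n\to\infty$ with $\vec u(t_n)$ bounded in $H$ has a subsequence along which $\vec u(t_n)-\vec v_L(t_n)\to(W,0)$ in $H$, for some $W\in\Sigma$.
\item[(b)] If $\vec u$ is bounded in $H$, or if $\Sigma$ has no unbounded connected subset, then the distance from $\vec u(t)-\vec v_L(t)$ to $\mathcal C\times\{0\}$ tends to zero as $t\to\infty$, for some compact connected $\mathcal C\subset\Sigma$.
\item[(c)] If $\Sigma$ is countable, which is the case whenever $\phi$ is real analytic in $|x|>0$, then there is $W\in\Sigma$ with
\[
 \lim_{t\to\infty}\|\vec u(t)-\vec v_L(t)-(W,0)\|_H=0.
\]
\end{itemize}
\end{theorem}

Thus if $\Sigma=\{0\}$, either $u$ scatters or $\|\vec u(t)\|_H\to\infty$. For $\phi\equiv1$ this is the radial conjecture of \cite{DY}. The next two theorems give rates. Let $q=3(p-1)/2$, so that $\dot H^{s_p}\subset L^q$.

\begin{theorem}\label{finite}
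There is $c=c(p)>0$ such that, if in addition $\vec u(0)\in\dot H^1\times L^2$ and $T_+<\infty$, then for all $t$ close to $T_+$
\[
 \|u(t)\|_{L^q}^q\ge c\,|\log(T_+-t)|,\qquad \|u(t)\|_{\dot H^{s_p}}^2\ge c\,|\log(T_+-t)|.
\]
\end{theorem}

\begin{theorem}\label{global}
Let $\phi\equiv1$.
\begin{itemize}
\item[(a)] There is $c=c(p)>0$ such that every solution with $T_+=\infty$ that does not scatter satisfies $\|\vec u(t)\|_H^2\ge c\log t$ for all large $t$.
\item[(b)] There is a non-scattering solution with $T_+=\infty$ and data in $H\cap(\dot H^1\times L^2)$ such that $\|\vec u(t)\|_H^2\simeq\log t$ for large $t$ and $\sup_{t\ge0}\|u(t)\|_{L^q}<\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
The rate in Theorem \ref{global}(a) is therefore optimal. For data of finite energy, a bound in $L^q$ excludes finite time blow-up but does not imply scattering. For $p=3$, global solutions with self-similar behaviour were constructed in \cite{DZ,DN}.
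\end{remark}

\begin{remark}
We do not decide whether $\Sigma$ can contain a continuum when $\phi$ is not analytic, nor whether a solution can then drift along it. Such drift occurs for a nonradial energy critical problem \cite{CHS}. We do not claim that the exponents in Theorem \ref{finite} are optimal. For finite time blow-up of data with infinite energy we obtain divergence of the norm, but no rate.
\end{remark}

\subsection{Main Idea}

The function $ru$ solves a wave equation in one space dimension, so it can be evolved in $r$, from large radii towards the origin. The data for this evolution are the incoming and the outgoing radiation. A bound at a single late time forces both to be small near many earlier times. Near such a time the solution follows a stationary solution from its outermost active scale inwards.

The principle that solutions without radiation are stationary is due to Duyckaerts, Kenig and Merle \cite{DKM}, as is the use of the regular part of a solution at the blow-up time. See \cite{S20} for subcritical non-radiative solutions, and \cite{JLX,DR2} for resolutions modelled on a set of stationary states. We implement this principle with weighted pointwise estimates in the tradition of John \cite{J}, without a profile decomposition.

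Theorem \ref{finite} follows the strategy of \cite{MR}: a localized virial identity, a radial interpolation inequality, and a count of scales. We combine it with Levine's concavity method \cite{L} and an envelope in the sense of Tao \cite{T}. The example in Theorem \ref{global}(b) is a truncated self-similar solution. Self-similar solutions of this kind go back to Kavian and Weissler \cite{KW}, and the profile is a ground state on hyperbolic space as in \cite{MS}.

\subsection{Structure of this paper}

Section 2 contains the linear and local theory, and Section 3 the facts about stationary solutions. Section 4 treats solutions with small radiation. Theorem \ref{main} is proved in Section 5, and Theorems \ref{finite} and \ref{global} in Section 6.

\section{Preliminary Results}

\subsection{Notations}

Solutions are understood as in \cite{S15}: $\vec u$ is continuous in $H$, satisfies Duhamel's formula, and has a finite Strichartz norm on compact time intervals. They exist locally and are unique, and the existence time is uniform on compact subsets of $H$. Constants depend only on $p$ unless we indicate otherwise. Put
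\[
 F(u)=|u|^{p-1}u,\quad \alpha=s_p-\tfrac12=\tfrac{p-3}{p-1}\in(0,\tfrac12),\quad \beta=1-2\alpha,
\]
\[
 w=ru,\qquad y=r^{-\alpha}|w|,\qquad \xi=t-r,\qquad \eta=t+r.
\]
We write $w(r,t)$ or $w[\xi,\eta]$ according to the coordinates used. The equation becomes
\begin{equation}\label{eq}
 w_{tt}-w_{rr}=4w_{\xi\eta}=N:=\phi(r)r^{1-p}F(w),\qquad |N|\le r^{\alpha-2}y^p .
\end{equation}
\emph{Rescaling by $\lambda$} means replacing $w$ by $\lambda^{-\alpha}w(\lambda r,\lambda t)$. It preserves the size of $y$ and replaces $\phi$ by $\phi(\lambda\,\cdot)$.

\subsection{Properties of $\dot H^{s_p}(\Rm)$ Functions}

For an interval $I$ let
\[
 \|f\|_I^2=\iint_{I\times I}\frac{|f(a)-f(b)|^2}{|a-b|^{1+2s_p}}\,da\,db,\qquad [f]_I=\sup_{a,b\in I}\frac{|f(a)-f(b)|}{|a-b|^\alpha}.
\]
Morrey's inequality gives $[f]_I\lesssim\|f\|_I$. Suppose $\|f\|_\Rm<\infty$. Then $[f]_I\to0$ as $|I|\to0$ or $\inf I\to\infty$. By density of test functions, $\osc_If=o(|I|^\alpha)$ as $|I|\to\infty$, uniformly in the position of $I$. Summing over dyadic intervals and using Young's inequality, we get
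\begin{equation}\label{dyadic}
 \sum_{k\in\mathbb Z}\Big([f]_{[s+2^{k-1},s+2^k]}^2+2^{-2k\alpha}\big(\osc_{[s,s+2^k]}f\big)^2\Big)\lesssim\|f\|_{(s,\infty)}^2,
\end{equation}
and similarly to the left of $s$. The dual form of Hardy's inequality reads
\begin{equation}\label{hardy}
 \|f\|_\Rm^2\lesssim\int_\Rm|x-s|^\beta|f'(x)|^2dx\qquad(s\in\Rm).
\end{equation}
The odd extension of $w(\cdot,t)$ has $\|w(\cdot,t)\|_\Rm\simeq\|u(t)\|_{\dot H^{s_p}}$. Hence $y\lesssim\|u(t)\|_{\dot H^{s_p}}$. On compact time intervals, $y$ is continuous and tends to zero uniformly as $r\to0$ and as $r\to\infty$.

\subsection{Local Theory}

The free wave with data $\vec u(\sigma)$ at time $\sigma$ has the form $r^{-1}(f_\sigma(\eta)-f_\sigma(\xi))$. We call $f_\sigma$, defined modulo constants, the \emph{profile} at time $\sigma$. It satisfies $\|f_\sigma\|_\Rm\simeq\|\vec u(\sigma)\|_H$. Integrating \eqref{eq} along rays that leave the axis gives, for $\sigma\le t\le\tau$ and in the sense of distributions,
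\begin{equation}\label{rays}
\begin{aligned}
 w_\eta&=f_\sigma'(\eta)+\tfrac12\int_r^{\eta-\sigma}N(r',\eta-r')\,dr',\\
 w_\xi&=-f_\tau'(\xi)-\tfrac12\int_r^{\tau-\xi}N(r',\xi+r')\,dr'.
\end{aligned}
\end{equation}
Duhamel's formula for $t\ge\sigma$ is
\begin{equation}\label{duhamel}
 w=f_\sigma(\eta)-f_\sigma(\xi)+\tfrac14\iint_{\xi'<\xi<\eta'<\eta,\ t'>\sigma}N\,d\xi'd\eta',
\end{equation}
and there is a similar formula for $t\le\sigma$. Define
\[
 \ell_\sigma=r^{-\alpha}|f_\sigma(\eta)-f_\sigma(\xi)|,\qquad d\mu=(\eta-\xi)^{-2}d\xi\,d\eta .
\]
Then $\|\ell_\sigma\|_{L^\infty}+\|\ell_\sigma\|_{L^2(\mu)}\lesssim\|f_\sigma\|_\Rm$.

\begin{lemma}[Small data]\label{small}
Let $\Omega$ be the part of $\{\sigma\le t<T_+\}$ where $\eta\le b$, or the part where $\xi\le b$, with $b\le\infty$. If $\ell_\sigma\le\eps$ on $\Omega$ and $\eps$ is small, then $y\le2\eps$ on $\Omega$ and $y\in L^2(\Omega,\mu)$.
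\end{lemma}

\begin{proof}
By \eqref{duhamel}, $y\le\ell_\sigma+C\cK(y^p1_\Omega)$ on $\Omega$, where
\[
 \cK h=(\eta-\xi)^{-\alpha}\iint_{\xi'<\xi<\eta'<\eta}(\eta'-\xi')^{\alpha-2}h\,d\xi'd\eta'.
\]
Direct integration shows that $\cK r^\gamma$ is a finite multiple of $r^\gamma$ when $0<\gamma+\alpha<1$. The same holds for the adjoint of $\cK$ in $L^2(\mu)$ when $0<\gamma-\alpha<1$. Taking $\gamma=0$, and $\gamma=\frac12$ in Schur's test, we see that $\cK$ is bounded on $L^\infty$ and on $L^2(\mu)$.

A continuity argument in $t$ gives $y\le2\eps$. Iterating $y\le\ell_\sigma+C\eps^{p-1}\cK(y1_\Omega)$ then gives $y\le\sum_{j\ge0}(C\eps^{p-1}\cK)^j\ell_\sigma\in L^2(\mu)$ on $\Omega$.
\end{proof}

\begin{lemma}[Continuation]\label{cont}
Let $s\in[0,T_+)$ and $0<\rho\le\infty$. Suppose $y(r,s)\le\eps$ for $r\le\rho$ and $[f_s]_{[s,s+\rho]}\le\eps$, with $\eps$ small.
\begin{itemize}
\item[(a)] If $\rho=\infty$, then $T_+=\infty$ and $u$ scatters.
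\item[(b)] If $2(T_+-s)\le\rho<\infty$, then $y$ is unbounded on $\{r\ge\rho/2,\ s\le t<T_+\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Omega=\{s\le t<T_+,\ \eta\le s+\rho\}$. On $\Omega$ we have $\ell_s\lesssim\eps$. This is clear when $\xi\ge s$. When $\xi<s$ it follows from
\[
 f_s(\eta)-f_s(\xi)=f_s(\eta)-f_s(2s-\xi)+w(s-\xi,s).
\]
So Lemma \ref{small} applies on $\Omega$. In case (b) the rest of the slab $\{s\le t<T_+\}$ lies in $\{r\ge\rho/2\}$ and has finite $\mu$-measure. Hence in case (a), or if (b) fails, $y$ is bounded and belongs to $L^2(\mu)$ on the whole slab.

For a test function $\psi$ and $s\le\tau'<\tau<T_+$, Duhamel's formula and the Cauchy--Schwarz inequality give
\begin{align*}
 |\langle f_\tau'-f_{\tau'}',\psi\rangle|&=\tfrac12\Big|\int_{\tau'}^\tau\!\int_0^\infty N\,(\psi(\eta)-\psi(\xi))\,dr\,dt\Big|\\
 &\lesssim\|y^p\|_{L^2(\{\tau'<t<\tau\},\mu)}\|\psi\|_{\dot H^{1-s_p}(\Rm)}.
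\end{align*}
Therefore $f_\tau$ converges in $\dot H^{s_p}(\Rm)$ as $\tau\to T_+$. The local theory forces $T_+=\infty$, and $u$ scatters. This proves (a), and is a contradiction in case (b).
\end{proof}

\section{Ground States}

We write $\cW=rW$, so that the stationary equation is
\begin{equation}\label{ode}
 \cW''+\phi(r)r^{1-p}F(\cW)=0.
\end{equation}
We use two facts from \cite[Sections 5--7]{S15}. First, a solution of \eqref{ode} on $(0,\infty)$ with $W\in\dot H^{s_p}$ belongs to $\Sigma$. Second, for $W\in\Sigma$ the function $\cW$ has a limit $A$ at infinity, and is the solution $\cW_A$ obtained near infinity by contraction from
\[
 \cW(r)=A-\int_r^\infty\!\int_s^\infty\phi(r')r'^{\,1-p}F(\cW(r'))\,dr'ds .
\]
Let $c_p=(\alpha(1-\alpha))^{1/(p-1)}$.

\begin{lemma}\label{auto}
If $\phi$ is constant, then $\Sigma=\{0\}$. If $\phi\equiv1$ and $x=r^{-\alpha}\cW$ for a solution $\cW$ of \eqref{ode} on $[1,\infty)$, then:
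\begin{itemize}
\item[(a)] if $0<\sup_{r\ge1}|x|<c_p$, then $\cW$ extends to $(0,\infty)$ and $x\to\pm c_p$ as $r\to0$;
\item[(b)] if $\sup_{r\ge1}|x-c_p|<c_p$, then $x\equiv c_p$.
\end{itemize}
\end{lemma}

\begin{proof}
In the variable $\log r$ we have $\ddot x-\beta\dot x-\alpha(1-\alpha)x+\phi F(x)=0$. Thus
\[
 G=\tfrac12\dot x^2-\tfrac12\alpha(1-\alpha)x^2+\tfrac{\phi}{p+1}|x|^{p+1}\quad\text{satisfies}\quad\dot G=\beta\dot x^2 .
\]
By the equation, $\dot x$ is bounded, or tends to zero, at any end where $x$ does. For $W\in\Sigma$ we get $G\to0$ at both ends, so $x=0$.

Let $\phi\equiv1$. By LaSalle's principle, bounded half-orbits converge to one of the equilibria $0,\pm c_p$. In (a) the forward limit is $0$, so $G<0$ along the orbit. Sublevel sets of $G$ are compact, so the backward half-orbit is global and bounded, with limit $\pm c_p$. In (b) the nondecreasing function $G$ tends to its minimum value, so the orbit is constant.
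\end{proof}

\begin{lemma}\label{boot}
If $|h|\le Mr^{1/2}$ and $|h''|\le M(|h|+r^{1-p}|h|^p)$ on $(0,1]$, then $|h'|\le C(M)$ there.
\end{lemma}

\begin{proof}
A bound $|h|\lesssim r^\gamma$ with $\alpha<\gamma\le1$ gives $|h''|\lesssim 1+r^{\gamma'-2}$, where $\gamma'-\alpha=p(\gamma-\alpha)$. If $\gamma'>1$, then $h'$ is bounded. If $\gamma'<1$, two integrations give $|h|\lesssim r^{\gamma'}$. We avoid $\gamma'=1$ by decreasing $\gamma$ slightly. Starting from $\gamma=\frac12>\alpha$, the process ends in finitely many steps.
\end{proof}

\begin{proposition}\label{analytic}
If $\phi$ is real analytic on $(0,\infty)$, then $\Sigma$ is countable.
\end{proposition}

\begin{proof}
Let $\mathcal V_a$ be the solution of \eqref{ode} with $\mathcal V_a/r\to a$ at the origin, also obtained by contraction. If $a,A\ne0$, then $\mathcal V_a/r$ and $\cW_A$ stay away from zero near $0$ and near $\infty$ respectively. So they depend analytically on $a$ and $A$ there.

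Analytic dependence persists through a zero. Indeed the zero is simple, and with $\cW$ as independent variable the pair $(r,v)=(r,\cW')$ solves
\[
 dr/d\cW=1/v,\qquad dv/d\cW=-\phi(r)r^{1-p}F(\cW)/v,
\]
whose right side is analytic in $(r,v)$. For $A\neq0$ in a bounded set and $R$ large, the nonzero elements of $\Sigma$ are thus the intersections of two analytic curves
\[
 a\mapsto(\mathcal V_a,\mathcal V_a')(R),\qquad A\mapsto(\cW_A,\cW_A')(R).
\]
Both are immersed, by uniqueness for the linearized equation. Near a non-isolated intersection $(a,A)$ they therefore coincide.

If $\Sigma$ is uncountable, there is such an intersection, and by oddness we may assume its second parameter is $A_0>0$. Let $(A_1,A_0]\subset(0,\infty)$ be the largest interval of parameters near which the curves coincide. On it, $A\mapsto W_A$ is a $C^1$ curve in $\dot H^1\cap L^{p+1}$ of critical points of $\int(\frac12|\nabla W|^2-\frac{\phi}{p+1}|W|^{p+1})$. The critical value $\frac{p-1}{2(p+1)}\|\nabla W_A\|_{L^2}^2$ is therefore a positive constant.

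It follows that $|\cW_A|\le Cr^{1/2}$ uniformly, and Lemma \ref{boot} bounds $\cW_A'$ on $(0,R]$. Along a sequence $A\downarrow A_1$, the functions $W_A$ then converge in $\dot H^1$ to $W_{A_1}\in\Sigma$. This limit is nonzero, so $A_1>0$. It is again a non-isolated intersection, which contradicts maximality.
\end{proof}

\section{Solutions with Small Radiation}

Define the sector and the diamond
\[
 Q(s)=\{|t-s|\le r\},\qquad D(s,\rho)=\{s-\rho\le\xi\le s\le\eta\le s+\rho\}\subset Q(s).
\]
A solution on $D(s,\rho)$ means a solution of \eqref{eq} there for which $w$ and $y$ are continuous, with $y=0$ at the vertex $r=0$. The \emph{outer sides} are $\xi=s-\rho$ and $\eta=s+\rho$, on which $\rho/2\le r\le\rho$. We measure the radiation by the scale invariant quantity
\[
 \cR(s,\rho)=y(\rho,s)+\big[w[s-\rho,\cdot\,]\big]_{[s,s+\rho]}+\big[w[\,\cdot\,,s+\rho]\big]_{[s-\rho,s]}.
\]
If $D(s,\rho)\subset\{0\le t\le\tau\}$, then \eqref{rays} gives
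\begin{equation}\label{Rbound}
 \cR(s,\rho)\le y(\rho,s)+[f_0]_{[s,s+\rho]}+[f_\tau]_{[s-\rho,s]}+C\rho^{1-\alpha}\!\int_{\rho/2}^\infty Y_s(r)^pr^{\alpha-2}dr,
\end{equation}
where $Y_s(r)=\sup\{y(r,t):|t-s|\le r,\ 0\le t\le\tau\}$. Inside the diamond,
\begin{equation}\label{goursat}
 w[\xi,\eta]=w[s-\rho,\eta]+w[\xi,s+\rho]-w[s-\rho,s+\rho]-\tfrac14\int_{s-\rho}^\xi\!\int_\eta^{s+\rho}N\,d\eta'd\xi'.
\end{equation}
The integral involves only radii $r'\ge r$. Differentiating in $\eta$ and setting $t=s$, we get
\begin{equation}\label{fs}
 [f_s]_{[s,s+\rho]}\le\cR(s,\rho)+C\sup_{D(s,\rho)}y^p .
\end{equation}

\subsection{Compactness and Rigidity}

In the next two lemmas $w_n$ solves \eqref{eq} with a coefficient $\phi_n$, $|\phi_n|\le1$, and $\phi_n\to\phi_*$ locally uniformly on $(0,\infty)$.

\begin{lemma}\label{stab}
Let $0<r_1\le\rho/2$, and let $\cW$ solve \eqref{ode} on $[r_1,\rho]$ with coefficient $\phi_*$. If $w_n\to\cW$ uniformly on the outer sides of $D(0,\rho)$, then $w_n\to\cW$ uniformly on $D(0,\rho)\cap\{r\ge r_1\}$. When $\cW=0$, the convergence of $\phi_n$ is not needed.
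\end{lemma}

\begin{proof}
Let $e_n(r)$ be the maximum of $|w_n-\cW|$ over the points of the diamond with radius at least $r$. As long as $e_n(r)\le1$ and $r\ge r_1$, formula \eqref{goursat} gives $e_n(r)\le o(1)+C\int_r^\rho e_n$. Apply Gronwall's inequality and a continuity argument.
\end{proof}

Let $Q_1=Q(0)\cap\{r\ge1\}$. We call a continuous function $w$ on $Q_1$ \emph{non-radiative} if $y$ is bounded and
\begin{equation}\label{nonrad}
 w_\eta=\tfrac12\int_r^\infty N(r',\eta-r')\,dr',\qquad w_\xi=-\tfrac12\int_r^\infty N(r',\xi+r')\,dr'.
\end{equation}

\begin{lemma}\label{compact}
Let $w_n$ be solutions on $D(0,\rho_n)$ with $\rho_n\to\infty$, $\cR(0,\rho_n)\to0$, and $y_n\le M$ for $r\ge1$. Then a subsequence converges locally uniformly on $Q_1$ to a non-radiative function with coefficient $\phi_*$.
\end{lemma}

\begin{proof}
Differentiate \eqref{goursat} in $\eta$ or in $\xi$. The result is \eqref{nonrad} with a truncated integral, plus the derivative of a function of one variable whose H\"older seminorm tends to zero. The integrands are bounded by $M^pr'^{\,\alpha-2}$. The Arzel\`a--Ascoli theorem and dominated convergence finish the proof.
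\end{proof}

\begin{lemma}\label{liouville}
There is $\eps_0=\eps_0(p)\in(0,c_p)$ with the following properties. Let $w$ be non-radiative.
\begin{itemize}
\item[(a)] If $y\le\eps_0$, then $w$ is independent of $t$.
\item[(b)] If the coefficient is $1$ and $|r^{-\alpha}w-c_p|\le\eps_0$, then $w=c_pr^\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{nonrad}, $w\in C^1$ and $\zeta=w_t$ satisfies $|\zeta|\le Cr^{\alpha-1}$, where $C$ may depend on $w$. Differentiating in $t$, we see that $\zeta$ satisfies \eqref{nonrad} with $N$ replaced by $V\zeta$, where $V=p\phi r^{-2}y^{p-1}$. Hence $|\zeta_r|+|\zeta_t|\le Cr^{\alpha-2}$.

(a) Let $S=\sup r^{1-\alpha}|\zeta|$. Then $|\zeta_r|\lesssim\eps_0^{p-1}Sr^{\alpha-2}$. Integrating from $r=\infty$ gives $S\lesssim\eps_0^{p-1}S$, so $S=0$.

(b) Here $\zeta\in C^2$, $\zeta_{tt}-\zeta_{rr}=V\zeta$, and $|r^2V-k|\lesssim\eps_0$ with $k=pc_p^{p-1}$. The density $e=\zeta_r^2+\zeta_t^2+k\zeta^2/r^2$ satisfies
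\[
 \partial_re-2\partial_t(\zeta_r\zeta_t)=2(kr^{-2}-V)\zeta\zeta_r-2kr^{-3}\zeta^2\ge-(2+C\eps_0)e/r .
\]
Let $\mathcal E(r)=\int_{-r}^re\,dt$. The boundary terms in $\mathcal E'$ are $e\pm2\zeta_r\zeta_t\ge0$, so $r^{2+C\eps_0}\mathcal E(r)$ is nondecreasing. But $\mathcal E(r)=O(r^{2\alpha-3})=O(r^{-2-\beta})$. If $C\eps_0<\beta$, this forces $\mathcal E=0$. So $w$ is stationary, and Lemma \ref{auto}(b) applies.
\end{proof}

\subsection{The Outermost Scale}

\begin{proposition}\label{outer}
Let $w_n$ be solutions of \eqref{eq} on $D_n=D(s_n,\rho_n)$ with $\cR(s_n,\rho_n)\to0$ and $\sup_{D_n}y_n\ge\eps$, where $0<\eps\le\eps_0$. Let $\lambda_n$ be the largest radius of a point of $D_n$ at which $y_n\ge\eps$. Then $\lambda_n/\rho_n\to0$. Along a subsequence, $\lambda_n\to\lambda\in[0,\infty]$ and
\[
 \lambda_n^{-\alpha}w_n(\lambda_nr,s_n+\lambda_nt)\to\cW(r)\quad\text{locally uniformly on }Q(0)\cap\{r>r_*\}.
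\]
Here $\cW$ is a nonzero solution of \eqref{ode} with coefficient $\phi(\lambda r)$, its maximal interval is $(r_*,\infty)$ with $r_*<1$, and $|\cW|\le\eps r^\alpha$ for $r\ge1$.
\end{proposition}

For $\lambda=0$ and $\lambda=\infty$ the coefficient means the constant $\phi(0)$ and $\phi(\infty)$.

\begin{proof}
Translate in time so that $s_n=0$. Lemma \ref{stab} with $\cW=0$, applied after rescaling by $\rho_n$, gives $\lambda_n/\rho_n\to0$. Now rescale by $\lambda_n$. Then $y_n\le\eps$ for $r\ge1$, with equality at some point with $r=1$. Lemmas \ref{compact} and \ref{liouville}(a) give a nonzero stationary limit on $Q_1$. Lemma \ref{stab} on $D(0,2)$ extends the convergence to $r>r_*$.
\end{proof}

\begin{corollary}\label{bdd}
Suppose in addition that $w_n(\cdot,s_n)=ru(\cdot,s_n)$, with $u(s_n)$ bounded in $\dot H^{s_p}$. Then $0<\lambda<\infty$, and hence $\rho_n\to\infty$. Along the subsequence, $w_n(r,s_n+t)\to rW(r)$ locally uniformly on $Q(0)\cap\{r>0\}$, with $W\in\Sigma\setminus\{0\}$.
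\end{corollary}

\begin{proof}
The bound on $u(s_n)$ bounds $r^{-\alpha}\cW$, so $r_*=0$. By Fatou's lemma, $\cW/r\in\dot H^{s_p}$. Lemma \ref{auto} excludes constant coefficients, so $0<\lambda<\infty$. Undo the rescaling.
\end{proof}

For $\phi\equiv1$ no bound is needed.

\begin{proposition}\label{epsreg}
Let $\phi\equiv1$. For each $\eps>0$ there is $\eps'=\eps'(\eps,p)>0$ such that every solution on $D(s,\rho)$ with $\cR(s,\rho)\le\eps'$ satisfies $y\le\eps$ on $D(s,\rho)$.
\end{proposition}

\begin{proof}
We may assume $\eps\le\eps_0$. If the claim fails, Proposition \ref{outer} and Lemma \ref{auto}(a) give rescaled solutions $w_n$ converging to some $\cW$ on $Q(0)\cap\{r>0\}$. After a change of sign, $r^{-\alpha}\cW\to c_p$ as $r\to0$. Choose $r_1$ with $|r^{-\alpha}\cW-c_p|\le\eps_0/2$ on $(0,r_1]$.

Since $y_n$ vanishes at the vertex, for large $n$ there is a largest $r_n<r_1$ with
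\[
 \max_{|t|\le r_n}|r_n^{-\alpha}w_n(r_n,t)-c_p|=\eps_0 .
\]
The convergence to $\cW$ shows that $r_n\to0$ and that $y_n$ is uniformly bounded for $r\ge r_n$. Rescale by $r_n$ and apply Lemma \ref{compact}. The limit is non-radiative and satisfies $|r^{-\alpha}w-c_p|\le\eps_0$ on $Q_1$, with equality at some point. This contradicts Lemma \ref{liouville}(b).
\end{proof}

\section{Proof of the Main Theorem}

Fix $t_n\to T_+$ with $\|\vec u(t_n)\|_H\le M$.

\subsection{Global Existence}

Suppose $T=T_+<\infty$.

\paragraph{Step 1} The function $y$ is bounded on $\{r\ge2r_0,\ 0\le t<T\}$ for each $r_0>0$. Indeed, on the region $\{t_n\le t<T,\ \xi\le t_n-r_0\}$, formula \eqref{duhamel} gives
\[
 y\le CM+Cr_0^{-2}(T-t_n)^2\sup y^p,
\]
with the supremum taken over the earlier points of the region. For large $n$, a continuity argument gives $y\le2CM$ there.

\paragraph{Step 2} Along a subsequence, $f_{t_n}-f_{t_n}(T)$ converges locally uniformly to some $f_*$ with $\|f_*\|_\Rm\lesssim M$. Let $v$ be the solution of (CP1) on $[T-\delta,T+\delta]$ with profile $f_*$ at time $T$, where $\delta<T$.

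Let $n\to\infty$ in the backward Duhamel formula from time $t_n$. It follows that on $\{\eta>T,\ T-\delta\le t<T\}$ the functions $w$ and $rv$ solve the same integral equation. Each domain of dependence stays away from the axis, so Step 1 and Gronwall's inequality give $w=rv$ there.

We extend $w$ by $rv$ to $T\le t\le T+\delta$. The extension solves \eqref{eq} for $\xi<T$. So \eqref{Rbound} holds for $s<T$ with $\tau=T+\delta$, where $f_\tau$ is the profile of $v$.

\paragraph{Step 3} The function $Y_T$ is bounded, and $Y_T(r)\to0$ as $r\to0$ because $w=rv$ near the vertex of $Q(T)$. As $s\uparrow T$, we have $Y_s\to Y_T$ pointwise and boundedly on each set $\{r\ge\rho/2\}$. Thus \eqref{Rbound} gives
\[
 \lim_{\rho\to0}\ \limsup_{s\uparrow T}\ \cR(s,\rho)=0 .
\]
Choose $\rho_n\to0$ so slowly that $\rho_n\ge2(T-t_n)$ and $\cR(t_n,\rho_n)\to0$. By Corollary \ref{bdd}, $\sup_{D(t_n,\rho_n)}y\to0$. By \eqref{fs}, Lemma \ref{cont}(b) applies at $s=t_n$ for large $n$. This contradicts Step 1. Hence $T_+=\infty$.

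\subsection{The Radiation Term}

The next lemma holds for every solution with $T_+=\infty$.

\begin{lemma}\label{far}
For each small $\eps>0$ there is $s_0=s_0(\eps,u)$ with the following property. If $s\ge s_0$, $\tau\ge2s$ and $\osc_{[-s,s]}f_\tau\le\eps s^\alpha$, then
\[
 y\lesssim\eps\quad\text{on}\quad\{\xi\le s,\ r\ge s/4,\ 0\le t\le\tau\}.
\]
\end{lemma}

\begin{proof}
Choose $s_0$ so that $\ell_0\le\eps$ wherever $r\ge s_0/4$. Then $y\le\eps$ on $\{t=0,\ r\ge s/4\}$, and $y\le2\eps$ on $\{\xi\le-s\}$ by Lemma \ref{small}. For $|b|\le s$, let $m(b)$ be the supremum of $y$ over the part of the stated region where $\xi\le b$. It is continuous in $b$, and $m(-s)\le2\eps$.

From a point of that part with $\xi>-s$, follow the line $\eta=\text{const}$ into the past until it meets $\xi=-s$ or $t=0$. The radius increases by at most $s\le4r$. Integrating the second formula of \eqref{rays} along this segment gives
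\[
 |w|\le2\eps(5r)^\alpha+\eps s^\alpha+Cs\,m(b)^pr^{\alpha-1}.
\]
So $m(b)\lesssim\eps+m(b)^p$, and the claim follows by continuity.
\end{proof}

Along a subsequence, $f_{t_n}-f_{t_n}(0)$ converges locally uniformly to some $g$ with $\|g\|_\Rm\lesssim M$. Let $v_L$ be the free wave with profile $g$. From now on in this section $Y_s$ is taken with $\tau=\infty$.

Since $\osc_{[-s,s]}g=o(s^\alpha)$, Lemma \ref{far} with $\tau=t_n$ and $n\to\infty$ shows that $y$ is $o(1)$ on $\{\xi\le s,\ r\ge s/4,\ t\ge0\}$ as $s\to\infty$. By dominated convergence, \eqref{rays} and \eqref{Rbound} then hold with $\tau=\infty$ and $f_\infty=g$. Consequently
\begin{equation}\label{quiet}
 \sup_{r\ge s/4}Y_s(r)\to0\quad\text{and}\quad\cR(s,s/2)\to0\qquad\text{as }s\to\infty .
\end{equation}

\subsection{Convergence along a Sequence}

Let $s_n\to\infty$ be any sequence with $\vec u(s_n)$ bounded in $H$. We set $w=N=0$ for $t<0$.

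\paragraph{Step 1} We claim that, along a subsequence and for some $W\in\Sigma$,
\begin{equation}\label{dn}
 d_n:=\sup_{Q(s_n)}r^{-\alpha}|w-\cW|\to0 .
\end{equation}
If $\liminf\sup_{Q(s_n)}y=0$, take $W=0$. Otherwise \eqref{quiet} and Corollary \ref{bdd} give $W\in\Sigma$, with locally uniform convergence in $r>0$. Since $r^{-\alpha}\cW\to0$ at $0$ and at $\infty$, it remains to show that $Y_{s_n}$ is uniformly small at both ends.

For every small $\eps$, Corollary \ref{bdd} shows that the radii $\lambda_n$ associated with $\eps$ are bounded. Together with \eqref{quiet}, this handles large $r$.

For small $r$, note that $Y_{s_n}\to r^{-\alpha}|\cW|$ boundedly on each set $\{r\ge\rho/2\}$. So \eqref{Rbound} gives $\lim_{\rho\to0}\limsup_n\cR(s_n,\rho)=0$. It follows that
\[
 \lim_{\rho\to0}\limsup_n\sup_{D(s_n,\rho)}y=0,
\]
since otherwise a diagonal sequence with $\rho\to0$ would contradict Corollary \ref{bdd}. This proves \eqref{dn}.

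\paragraph{Step 2} The functions $Y_{s_n}$ are bounded in $L^2(dr/r)$. Write $s=s_n$. Duhamel's formula from time $s$, in both directions, gives
\[
 Y_s(r)\lesssim r^{-\alpha}\osc_{[s-2r,s+2r]}f_s+\int_0^{2r}(r'/r)^\alpha\,Y_s(r')^p\,\frac{dr'}{r'}.
\]
The first term is bounded in $L^2(dr/r)$ by \eqref{dyadic}. The integral operator is bounded on $L^2(dr/r)$ and on $L^\infty$. By \eqref{dn}, for any $\eps>0$ there are $R$ and $C_W$ with $Y_s^p\le\eps Y_s+C_W1_{[1/R,R]}$ for large $n$. Iteration, as in Lemma \ref{small}, gives the claim.

\paragraph{Step 3} Extend $\cW$ as an odd function. The profile of $\vec u(s_n)-\vec v_L(s_n)-(W,0)$ at time $s_n$ is $e_n=f_{s_n}-g-\frac12\cW(\cdot-s_n)$. We have $\cW'(r)=\int_r^\infty\phi r'^{\,1-p}F(\cW)\,dr'$. Using \eqref{rays} at $t=s_n$, with $\sigma=0$ and $\tau=\infty$, we find
\[
 e_n'=(f_0-g)'1_{(s_n,\infty)}+J_n,
\]
where
\[
 r^{1-\alpha}|J_n(s_n\pm r)|\lesssim d_n\int_r^\infty(r/r')^{1-\alpha}\big(Y_{s_n}(r')+r'^{-\alpha}|\cW(r')|\big)^{p-1}\frac{dr'}{r'} .
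\]
The function in parentheses is bounded in $L^2(dr/r)\cap L^\infty$. So the left side tends to zero in $L^2(dr/r)$. By \eqref{hardy}, the primitive of $J_n$ tends to zero in $\dot H^{s_p}(\Rm)$. By \eqref{dyadic}, the primitive of the other term has norm $\lesssim\|f_0-g\|_{(s_n,\infty)}\to0$. Hence $\|e_n\|_\Rm\to0$, which proves Theorem \ref{main}(a).

\subsection{Completion of the proof}

The path $\gamma(t)=\vec u(t)-\vec v_L(t)$ is continuous in $H$. If it is bounded, then by (a) it is precompact, and its $\omega$-limit set is a compact connected subset of $\Sigma\times\{0\}$.

Suppose it is unbounded. We may assume $\gamma(t_n)\to(W_*,0)$. For large $R$, let $t_n'$ be the first time after $t_n$ with $\|\gamma\|_H=R$. By (a), the union of the arcs $\gamma([t_n,t_n'])$ is precompact. Their set of limit points is then a connected subset of $\Sigma\times\{0\}$ that contains $(W_*,0)$ and a point of norm $R$. So the component of $W_*$ in $\Sigma$ is unbounded. This proves (b).

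A countable connected metric space is a point, so (c) follows from (b) and Proposition \ref{analytic}. \qed

\section{Growth of the Critical Norm}

\subsection{Finite Time Blow-up}

We prove Theorem \ref{finite}. Write $T=T_+$ and $K(t)=\|\nabla u\|_{L^2}^2+\|u_t\|_{L^2}^2$. By the standard subcritical local theory in $\dot H^1\times L^2$ and persistence of regularity, $K$ is finite on $[0,T)$, the energy $E=\frac12K-\frac1{p+1}\int\phi|u|^{p+1}$ is conserved, and
\begin{equation}\label{Klow}
 K(t)\gtrsim(T-t)^{-\beta}.
\end{equation}
Fix $t_1\in[T/2,T)$ and $\kappa\in\{1,q/2\}$. Note that $2s_p=2-\beta$, and set
\[
 m(R,t)=R^{\beta-2}\int_{|x|\le R}u^2dx,\qquad S=\sum_{k\in\mathbb Z}m(2^k,t_1)^\kappa .
\]
For $\kappa=1$, Hardy's inequality gives $S\lesssim\|u(t_1)\|_{\dot H^{s_p}}^2$. For $\kappa=q/2$, H\"older's inequality on dyadic annuli and Young's inequality give $S\lesssim\|u(t_1)\|_{L^q}^q$. It therefore suffices to prove
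\begin{equation}\label{goal}
 |\log(T-t_1)|\le CS+C_u,
\end{equation}
where $C_u$ may depend on $u$ but not on $t_1$.

\paragraph{Step 1. The virial inequality} Let $0\le\chi\le1$ be a standard cut-off, equal to $1$ on $|x|\le R$ and supported in $|x|\le2R$. Put $I(t)=\int\chi u^2$. Then
\begin{equation}\label{vir}
\begin{aligned}
 I''={}&2\int\chi(u_t^2-|\nabla u|^2)+(p+1)(K-2E)\\
 &-2\int(1-\chi)\phi|u|^{p+1}+\int u^2\Delta\chi .
\end{aligned}
\end{equation}
Let $\nu=\frac{p+3}{5-p}$. On the annulus $\mathcal A=\{\rho\le|x|\le2\rho\}$, the one-dimensional Gagliardo--Nirenberg inequality and Young's inequality give
\[
 \int_{\mathcal A}|u|^{p+1}\le\tfrac12\int_{\mathcal A}|\nabla u|^2+C\rho^{-\beta}(m+m^\nu)(2\rho,t).
\]
Hence
\begin{equation}\label{vir2}
\begin{gathered}
 I''\ge(p+2)\int\chi u_t^2+K-B,\\
 B=C|E|+C\sum_{j\ge1}(2^jR)^{-\beta}(m+m^\nu)(2^jR,t).
\end{gathered}
\end{equation}
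Suppose $B\le\bar B$ on $[t_1-\frac32\tau,t_1]\subset[0,t_1]$, with $\bar B>0$. Let $J=I+\bar B\tau^2$ and $\gamma=\frac{p-2}4$. Since $I'^2\le4I\int\chi u_t^2$, we have $J''\ge(1+\gamma)J'^2/J-J/\tau^2$. So the positive function $\psi=J^{-\gamma}$ satisfies $\psi''\le\gamma\tau^{-2}\psi$. Compare it with the solution of the corresponding equality that equals $\psi(t_1)$ at $t_1$ and vanishes at $t_1-\frac32\tau$. This gives
\begin{equation}\label{harnack}
 \sup_{[t_1-\tau,t_1]}I\lesssim I(t_1)+\bar B\tau^2 .
\end{equation}

\paragraph{Step 2. Large scales} By Lemma \ref{small} there is $k_0=k_0(u)$ with $y\le1$ for $r\ge2^{k_0}$ and $0\le t<T$. For $R\ge2^{k_0}$, formula \eqref{vir} gives $I''\ge-C_u$, so $I\le I(0)+I(t_1)+C_u$ on $[0,t_1]$. Thus there is $\Lambda=\Lambda(u)\ge1$ such that
\[
 m(2^k,t)\le\Lambda(1+S)\qquad\text{for }k\ge k_0,\ 0\le t\le t_1 .
\]
We enlarge $\Lambda$ so that $\Lambda\ge|E|2^{k_0\beta}$ and $2^{k_0}\Lambda^{-\nu}\le T/3$.

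\paragraph{Step 3. Induction on the scale} Let $b_k=m(2^{k+1},t_1)$ for $k<k_0$, and $b_k=\Lambda(1+S)$ for $k\ge k_0$. With $\delta=\beta/(3\nu)$ and a small $\theta=\theta(p)\in(0,1)$, set
\[
 a_k=\max\Big(1,\ \sup_{j\ge k}2^{-\delta(j-k)}b_j\Big),\qquad \tau_k=\theta\,2^ka_k^{-\nu}.
\]
For $j\ge1$ we have $a_{k+j}\le2^{j\delta}a_k$, and so $\tau_{k+j}\ge\frac32\tau_k$. For $k<k_0$, our choice of $\Lambda$ gives $\frac32\tau_k\le t_1$ and $|E|\le2^{-k\beta}a_k$. We claim that, for a constant $C_1\ge1$ independent of $\theta$,
\[
 m(2^k,t)\le C_1a_k\qquad\text{for }t\in[t_1-\tau_k,t_1]\cap[0,t_1].
\]
For $k\ge k_0$ this is Step 2. Let $k<k_0$, assume the claim for all larger indices, and take $R=2^k$. On $[t_1-\frac32\tau_k,t_1]$ we have
\[
 B\le\bar B:=C2^{-k\beta}(C_1a_k)^\nu,
\]
because $\delta\nu<\beta$. Now \eqref{harnack} gives $m(2^k,t)\le C(a_k+\theta^2C_1^\nu)$ on $[t_1-\tau_k,t_1]$. The induction closes if we take $C_1=2C$ and then $\theta$ small.

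\paragraph{Step 4. Counting the scales} Suppose $k<k_0$, $\theta2^{k-\nu}\ge T-t_1$ and $a_k\le2$. Then $\tau_k\ge T-t_1$ and $\bar B\lesssim\theta^\beta\tau_k^{-\beta}$. If $\theta$ is small, \eqref{Klow} and \eqref{vir2} give $I''\gtrsim\tau_k^{-\beta}$ on $[t_1-\tau_k,t_1]$. Since $I\ge0$, its supremum on this interval is $\gtrsim\tau_k^{2-\beta}$. For small $\theta$, \eqref{harnack} then forces $I(t_1)\gtrsim\tau_k^{2-\beta}$. That is, $b_k\ge c(p)>0$.

So each $k<k_0$ with $\theta2^{k-\nu}\ge T-t_1$ satisfies $b_k\ge c(p)$ or $a_k>2$. The first alternative occurs at most $CS$ times. The second requires some $j\ge k$ with $b_j>2^{1+\delta(j-k)}$. Each $j<k_0$ serves at most $Cb_j^\kappa$ values of $k$. The indices $j\ge k_0$ together serve at most $C\log(2\Lambda(1+S))$ values of $k<k_0$. This proves \eqref{goal}. \qed

\subsection{Global Solutions}

We prove Theorem \ref{global}(a). Fix $\eps$ small enough for Lemma \ref{cont}, let $\eps'$ be given by Proposition \ref{epsreg}, and fix $\eps''\ll\min(\eps,\eps')$. Take $s_0$ from Lemma \ref{far} for $\eps''$, and so large that $[f_0]_{[s_0,\infty)}\le\eps''$. Suppose that for some $\tau$ and some $s=2^k\in[s_0,\tau/2]$,
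\begin{equation}\label{good}
 [f_\tau]_{[s/2,s]}+s^{-\alpha}\osc_{[-s,s]}f_\tau\le\eps''.
\end{equation}
Lemma \ref{far} and \eqref{Rbound} give $\cR(s,s/2)\lesssim\eps''$. By Proposition \ref{epsreg} and Lemma \ref{far}, $y\le\eps$ on $Q(s)\cap\{0\le t\le\tau\}$. By \eqref{rays}, $[f_s]_{[s,\infty)}\le\eps''+C\eps^p\le\eps$. So $u$ scatters, by Lemma \ref{cont}(a).

If $u$ does not scatter, \eqref{good} therefore fails for every dyadic $s\in[s_0,\tau/2]$. Then \eqref{dyadic} gives $\|f_\tau\|_\Rm^2\gtrsim\eps''^2(\log\tau-C_u)$, and $\eps''$ depends only on $p$. \qed

\subsection{A Solution with the Minimal Growth}

We prove Theorem \ref{global}(b).

\paragraph{The self-similar solution} Minimize $\int_0^\infty(h'^2+\alpha^2h^2)\,d\theta$ over $h\in H^1_0(0,\infty)$, subject to $\int_0^\infty(\sinh\theta)^{1-p}|h|^{p+1}d\theta=1$. A minimizing sequence satisfies $|h|\le C\min(\theta^{1/2},1)$. Since $p<5$, the constraint passes to the weak limit by dominated convergence. A multiple of a nonnegative minimizer is a positive solution of
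\[
 -h''+\alpha^2h=n:=(\sinh\theta)^{1-p}h^p,\qquad h(0)=0,
\]
with $h,h'\to0$ at infinity. By Lemma \ref{boot}, $h'$ is bounded near $0$. Integrating the identities
\[
 \big(e^{\alpha\theta}(\alpha h-h')\big)'=e^{\alpha\theta}n,\qquad \big(e^{-\alpha\theta}(\alpha h+h')\big)'=-e^{-\alpha\theta}n
\]
gives first $|h|+|h'|\lesssim e^{-\alpha\theta}$, and then $|\alpha h+h'|\lesssim e^{-(2p-4+\alpha)\theta}$.

For $0<\xi\le\eta$ define
\[
 w_S=(\xi\eta)^{\alpha/2}h(\theta),\qquad \theta=\tfrac12\log(\eta/\xi).
\]
We have $r=(\xi\eta)^{1/2}\sinh\theta$ and $4\partial_\xi\partial_\eta w_S=(\xi\eta)^{\alpha/2-1}(\alpha^2h-h'')$. So $w_S$ solves \eqref{eq} with $\phi\equiv1$. The bounds on $h$ give
\begin{equation}\label{ws}
 |w_S|\lesssim\xi^\alpha r/t,\qquad|\partial_\xi w_S|\lesssim\xi^{\alpha-1},\qquad|\partial_\eta w_S|\lesssim\xi^{\alpha-1}(\xi/\eta)^{p-1}.
\end{equation}

\paragraph{Removing the singularity on the cone} Let $\chi(\xi)$ be smooth, equal to $0$ for $\xi\le\frac12$ and to $1$ for $\xi\ge1$. Write $N(w)=r^{1-p}F(w)$. On $\{t\ge t_0\}$ we seek $w=\chi w_S+z$, where $z=0$ for $\xi\ge1$, and for $\xi\le1$
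\[
 z=\tfrac14\int_\xi^1\!\int_\eta^\infty\big(N(\chi w_S+z)-\chi N(w_S)-4\chi'\partial_\eta w_S\big)\,d\eta'd\xi'.
\]
On $\{\xi\le1,\ t\ge t_0\}$ we have $r\simeq\eta\gtrsim t_0+|\xi|$. When $|z|\le1$, the integrand and its derivative in $z$ are $O(\eta'^{\,1-p})$, by \eqref{ws}. Their integrals are therefore $O(\eta^{3-p})$. For large $t_0$ the right side is a contraction on the continuous functions with $|z|\le1$. The fixed point is $C^1$, also across $\xi=1$, and
\[
 |z|\lesssim\eta^{3-p},\qquad|z_\xi|+|z_\eta|\lesssim\eta^{2-p}.
\]
By construction, $w$ solves \eqref{eq} for $t\ge t_0$.

\paragraph{The norms} The profile of $w$ at time $t$ satisfies
\[
 |f_t'(x)|\lesssim|x|^{\alpha-1}1_{[1/2,2t]}(x)+(t+|x|)^{2-p}.
\]
By \eqref{hardy} and dominated convergence, $u=w/r$ has $\vec u\in C([t_0,\infty);H\cap(\dot H^1\times L^2))$ and $\|\vec u(t)\|_H^2\lesssim\log t$.

Moreover $|u|\lesssim t^{-2/(p-1)}$ for $r\le t$, and $|u|\lesssim1/r$ for $r\ge t$. Since $q>3$, the function $u(t)$ is bounded in $L^q\cap L^\infty$. In particular its Strichartz norm is finite on compact intervals, so $u$ is a solution of (CP1).

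Finally, $y(t/2,t)$ is a positive constant, whereas it tends to zero for any scattering solution. So $u$ does not scatter, and part (a) gives $\|\vec u(t)\|_H^2\gtrsim\log t$. A time translation completes the proof. \qed

\end{document}
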